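\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\car}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\title{A reverse Severi inequality for varieties with finite Albanese morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

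\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n$ with finite Albanese morphism. The Severi inequality says that $K_X^n\geq 2\,n!\,\chi(\omega_X)$. We prove the reverse inequality $K_X^n\leq C_n\,\chi(\omega_X)$, where $C_n$ depends only on $n$. It follows that the varieties of general type in this class with given $n$ and $\chi(\omega_X)$ have finitely many deformation types. It also follows that $(K_X+(n+1)H)^n\leq C_n\,h^0(K_X+nH)$ for every ample and globally generated line bundle $H$ on an arbitrary projective manifold.

We also extend to all dimensions the topological form $c_2\leq 8\chi$ of the Severi inequality. If the divisorial part of the ramification of the finite Albanese morphism is reduced, then $(-1)^n\chi_{\mathrm{top}}(X)\leq 2^n n!\,\chi(\omega_X)$. This bound is sharp.
\end{abstract}

\tableofcontents

\section{Introduction}

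Let $X$ be a smooth minimal variety of general type and maximal Albanese dimension. Write $n$ for its dimension, $q$ for its irregularity and $\chi(\omega_X)=(-1)^n\chi(\O_X)$. The starting point of the geography of these varieties is the Severi inequality
\begin{equation}\label{sev}
K_X^n\geq 2\,n!\,\chi(\omega_X),
\end{equation}
due to Pardini \cite{Pa} for surfaces and to Barja \cite{Ba} and Zhang \cite{Zh} in general. For surfaces the region near this line is now well understood. The equality case is described in \cite{BPS1,LZ}. Lu and Zuo \cite{LZ} found the further Severi lines $K_X^2=4\chi+4(q-2)$, and Conti \cite{Co} described the surfaces on and close to them in the range $K_X^2<\frac92\chi$. The conjectures of Reid and Manetti refining \eqref{sev} have recently been proved in \cite{DJLL,DLL}. Refinements in higher dimension are in \cite{BPS2,Ji}.

All these results bound $K_X^n$ from below. Here we ask how far from the Severi line a variety can be. For $n=2$ one has $K_X^2\leq 9\chi$. For $n=3$ and $K_X$ ample, Yau's inequality \cite{Ya} gives $K_X^3\leq 64\,\chi(\omega_X)$. For $n\geq 4$ the Todd genus involves higher Chern classes and this argument no longer applies. Green and Lazarsfeld \cite{GL} proved that $\chi(\omega_X)\geq 0$, and Koll\'ar \cite{Ko} conjectured that $\chi(\omega_X)>0$ for all varieties of general type and maximal Albanese dimension. Ein and Lazarsfeld \cite{EL} confirmed this when the Albanese image is not fibred by tori, and gave a counterexample in general. So a bound for the volume in terms of $\chi(\omega_X)$ needs some hypothesis.

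Our first result gives such a bound whenever the Albanese morphism contracts no curve. This class contains all smooth subvarieties of abelian varieties and all their smooth branched covers, with no restriction on the degree or the ramification.

\begin{theorem}\label{main}
For every $n\geq 1$ there is an explicit constant $C_n$ such that every smooth projective variety $X$ of dimension $n$ with finite Albanese morphism satisfies
\[K_X^n\leq C_n\,\chi(\omega_X).\]
\end{theorem}

Together with \eqref{sev}, this confines these varieties to the region between two lines, as for surfaces. When $K_X$ is ample all Chern numbers are bounded by a multiple of $K_X^n$ (cf.\ \cite{DS}), so they are bounded by a multiple of $\chi(\omega_X)$. The theorem fails if finiteness is weakened to generic finiteness, or if terminal singularities are allowed (Example \ref{exEL}). It has the following consequences, the second of which involves no hypothesis on the irregularity.

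\begin{corollary}\label{cor}
\begin{enumerate}
\item For fixed $n$ and $\chi$, the smooth projective $n$-folds of general type with finite Albanese morphism and $\chi(\omega_X)=\chi$ have finitely many deformation types.
\item Let $H$ be an ample and globally generated line bundle on any smooth projective $n$-fold $X$. Then
\[(K_X+(n+1)H)^n\leq C_n\,h^0(K_X+nH).\]
\end{enumerate}
\end{corollary}

The second result concerns the signed Euler number
\[c(X)=(-1)^n\chi_{\mathrm{top}}(X)=\int_Xc_n(\Omega^1_X).\]
By Noether's formula, the Severi inequality for surfaces reads $c(X)\leq 8\chi$, and the Severi lines are $c(X)=8\chi-4(q-2)$. In this form it is a lower bound for $\chi$, and it has an extension to higher dimension which is different from \eqref{sev}. Let $Z$ be the fixed divisor of the linear system given by the image of $\bigwedge^nH^0(\Omega_X^1)\to H^0(\omega_X)$. It is the divisorial part of the ramification of the Albanese morphism.

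\begin{theorem}\label{top}
Let $X$ be a smooth projective variety of dimension $n$ with finite Albanese morphism. If $Z$ is reduced (possibly zero), then
\[c(X)\leq 2^n\,n!\,\chi(\omega_X).\]
More generally, if $e\geq 2$ is an integer and all multiplicities of $Z$ are at most $e-1$, then $c(X)\leq e^n\,n!\,\chi(\omega_X)$.
\end{theorem}

The constant $2^nn!$ is attained in every dimension (Example \ref{exdouble}). We do not know whether it remains valid when $Z$ is not reduced. Our value of $C_n$, on the other hand, is very large and is not meant to be optimal.

Both theorems are proved by reduction modulo a large prime $p$. We differentiate $n$-forms a number of times proportional to $p$. The number of independent forms so obtained is measured by $c(X)$, and the Cartier operator turns these forms back into regular ones. The difficulty is that, when the ramification indices are large, derivatives can vanish modulo $p$ very early. We overcome it by bounding the length of a chain of lattices in $p$-adic de Rham cohomology.

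We use Pardini's covering trick \cite{Pa}, an estimate for $p$-adic denominators of the kind proved by Abbott, Kedlaya and Roe \cite{AKR}, and a quantitative version of the argument of Popa and Schnell \cite{PS} on zeros of one-forms. Differential operators and the Cartier isomorphism are also used by Liu, Yau and Zhang \cite{LYZ} in a local problem, the comparison of the Milnor number and the geometric genus of a hypersurface singularity.

\paragraph{Notation and conventions}
Varieties are complex unless another base is specified. Throughout, $X$ is smooth, connected and projective of dimension $n\geq1$, and $a\colon X\to A$ is its Albanese morphism. Note that $a$ is finite as soon as $X$ has a finite morphism to some abelian variety. In that case $X$ contains no rational curves, so $K_X$ is nef, and it is ample if it is big. We denote an element of $\Pic^0(A)$ and its pull-backs by the same letter. The Lie derivative along a vector field $v$ is $\mathcal L_v=d\iota_v+\iota_vd$.

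\section{Preliminaries}

This section collects the four tools used in the proofs.

\subsection{Albanese coverings}\label{cov}

Let $\pi\colon X\to\PP^n$ be a finite morphism, let $H=\pi^*\O(1)$ and let $R$ be the ramification divisor. Then $R\sim K_X+(n+1)H$. By Kodaira vanishing and Castelnuovo--Mumford regularity, $\O_X(R)$ has no higher cohomology and is globally generated. If $H_0$ and $H_1$ are the preimages of two general hyperplanes, we set
\begin{equation}\label{delta}
\delta(\pi)=(-1)^n\chi_{\mathrm{top}}\bigl(X\setminus(H_0\cup H_1)\bigr)=\sum_{i=0}^n(i+1)\,c_{n-i}(\Omega^1_X)\,H^i .
\end{equation}
The right-hand side is the top Chern number of $\Omega^1_X(\log(H_0+H_1))$.

Now assume that $a$ is finite, and fix a very ample line bundle $L$ on $A$. As in \cite{Pa}, let $a_d\colon X_d\to A$ be the base change of $a$ by the multiplication by $d$. Then $X_d\to X$ is a connected \'etale cover of degree $d^{2q}$. Put $H_d=a_d^*L$. A general choice of $n+1$ sections of $L$ gives a finite morphism $\pi_d\colon X_d\to\PP^n$, with ramification divisor $R_d$.

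The class $d^2H_d$ is numerically the pull-back of $a^*L$. Hence an intersection number of Chern classes of $X_d$ with a positive power of $H_d$ is $O(d^{2q-2})$. By Riemann--Roch and \eqref{delta}, as $d\to\infty$ we get
\begin{equation}\label{limits}
\frac{\delta(\pi_d)}{d^{2q}}\to c(X),\qquad
\frac{h^0(R_d)}{d^{2q}}\to\chi(\omega_X),\qquad
\frac{(2R_d+H_d)^{n-1}R_d}{d^{2q}}\to 2^{n-1}K_X^n .
\end{equation}

\subsection{Zeros of one-forms}

We need two results of Green and Lazarsfeld \cite{GL}.

\begin{theorem}\label{gl}
Let $Y$ be a smooth projective $n$-fold with a morphism to an abelian variety $A$ which is generically finite onto its image.
\begin{enumerate}
\item For general $P\in\Pic^0(A)$ one has $H^i(Y,P)=0$ for $i<n$. Hence $\chi(\omega_Y)=h^0(\omega_Y\otimes P)$ and, by Hodge symmetry, $H^0(\Omega_Y^{n-1}\otimes P)=0$.
\item For every $P\in\Pic^0(A)$ and every holomorphic one-form $\gamma$, the spectral sequence with $E_1^{i,j}=H^j(\Omega^i_Y\otimes P)$ which computes the hypercohomology of $(\Omega_Y^\bullet\otimes P,\gamma\wedge)$ degenerates at $E_2$.
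\end{enumerate}
\end{theorem}

For general $P$ it follows that $E_\infty^{n,0}=E_1^{n,0}$, so the natural map
\begin{equation}\label{edge}
H^0(\omega_Y\otimes P)\longrightarrow\HH^n(\Omega_Y^\bullet\otimes P,\gamma\wedge)
\end{equation}
is injective. The next lemma uses the cyclic covering construction of Viehweg and Zuo in the manner of \cite{PS}.

\begin{lemma}\label{zeros}
If $a$ is finite, then $K_X^n\leq n^n\,c(X)$.
\end{lemma}

\begin{proof}
Since $a$ is finite, the locus where $da$ has rank $r$ has dimension at most $r$. So the pairs $(x,\gamma)\in X\times H^0(\Omega^1_A)$ such that $a^*\gamma$ vanishes at $x$ form a set of dimension at most $q$. A general $\gamma$ therefore has a finite zero scheme on $X$, of length $c(X)$.

Suppose that $K_X^n>n^nc(X)$. By continuity of the volume, $\vol(K_{X_d}-H_d)>n^nc(X_d)$ for large $d$. We replace $X$ by $X_d$ and write $H=H_d$. The ideal $I$ of the zero scheme of $\gamma$ is locally generated by a regular sequence, so $I^{nm}$ has colength $c(X)\binom{nm+n-1}{n}$. Thus for large $m$ there is a nonzero section of $\O_X(m(K_X-H))\otimes I^{nm}$.

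Take a generically finite morphism $f\colon Y\to X$, with $Y$ smooth and projective, such that this section has an $m$-th root on $Y$ and $I\O_Y=\O_Y(-F)$ is invertible. The root is a nonzero section of $f^*(K_X-H)-nF$. Multiplying it by a general section of $L\otimes P$, we find
\[0\neq s\in H^0\bigl(f^*\omega_X(-nF)\otimes P\bigr)\subseteq H^0(\omega_Y\otimes P)\]
for any $P\in\Pic^0(A)$.

The form $\gamma$ is a nowhere vanishing section of $f^*\Omega^1_X(-F)$. So the Koszul complex with terms $f^*\Omega^i_X(-iF)\otimes P$ and differential $\gamma\wedge$ is exact. This complex maps to $(\Omega^\bullet_Y\otimes P,\gamma\wedge)$, and $s$ is a section of its last term. Hence $s$ lies in the kernel of \eqref{edge}, which is a contradiction for general $P$.
\end{proof}

\subsection{The Cartier operator}\label{cartier}

Let $U$ be a smooth $n$-dimensional variety over an algebraically closed field of characteristic $p$. The Cartier operator $\car$ is an additive operator on $n$-forms (cf.\ \cite[\S1.3]{BK}). It preserves regular forms, kills exact forms and satisfies $\car(g^pm)=g\,\car(m)$. Let $z_1,\dots,z_n$ be \'etale or formal coordinates and $dz=dz_1\wedge\dots\wedge dz_n$. Every $n$-form has a unique expression
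\[m=\sum_{\alpha\in[0,p-1]^n}g_\alpha^p\,z^\alpha\,dz,\]
and then $\car(m)=g_{(p-1,\dots,p-1)}\,dz$. In particular $m$ is determined by the $p^n$ forms $\car(z^\alpha m)$ with $\alpha\in[0,p-1]^n$.

\subsection{Relative cohomology and forms with poles}

We use the following form of the weak Lefschetz theorem (\cite[Lemma 3.3]{Be}, see also \cite{dCM}).

\begin{theorem}\label{basic}
Let $\mathcal F$ be a perverse sheaf on $\A^n$ and let $\Pi$ be a general affine hyperplane. Then $H^i(\A^n,\Pi;\mathcal F)=0$ for $i\neq0$.
\end{theorem}

Next let $\oo$ be a discrete valuation ring of characteristic zero whose uniformizer is a prime number $p$. Let $Y$ be smooth and projective of relative dimension $n$ over $\oo$. Let $E+T$ be a relative simple normal crossing divisor such that $U=Y\setminus E$ is affine. For $b\geq0$ consider the de Rham complex
\[\cK_b=\Omega^\bullet_{Y/\oo}(\log(E+T))(bE-T).\]
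After inverting $p$, each $\HH^n(\cK_b)$ is the relative de Rham cohomology $H^n_{\mathrm{dR}}(U,U\cap T)$ of the generic fibre. This is the space of $n$-forms on $U$ modulo the differentials of the $(n-1)$-forms whose pull-back to $T$ is zero. We write $[m]$ for the class of an $n$-form $m$. The following is a variant of the estimate in \cite[\S2.2]{AKR}.

\begin{lemma}\label{denom}
Let $b<p^2$ and $m\in H^0(Y,\omega_{Y/\oo}(bE))$. Then $p^{n(n+1)}[m]$ lies in the image of $\HH^n(\cK_0)$.
\end{lemma}

\begin{proof}
It is enough to show that $p^n$ kills the cohomology sheaves of $\cK_b/\cK_0$. Indeed there are at most $n+1$ of them, so $p^{n(n+1)}$ then kills $\HH^n(\cK_b/\cK_0)$.

This statement is local. Choose \'etale coordinates $x_1,\dots,x_n$ in which $E+T$ is a union of coordinate hyperplanes. We pass from $\cK_0$ to $\cK_b$ in at most $n$ steps, allowing poles along one more component of $E$ at each step. Let $\mathcal Q$ be the quotient complex at the step corresponding to $E_1=\{x_1=0\}$.

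The coordinates identify the completion of $\O_Y$ along $E_1$ with $\O_{E_1}[[x_1]]$. Thus $\mathcal Q$ is a direct sum of complexes $\mathcal Q_j$, for $1\leq j\leq b$, on which the Lie derivative along $x_1\partial/\partial x_1$ acts as $-j$. By Cartan's formula this Lie derivative is homotopic to zero. So $j$ kills the cohomology of $\mathcal Q_j$. Since $j<p^2$, so does $p$.
\end{proof}

\section{Examples}

The first three examples concern the constants and the hypotheses of Theorems \ref{main} and \ref{top}. The last one shows the obstacle that the proof of Theorem \ref{main} has to overcome.

\begin{example}[Double covers]\label{exdouble}
Let $M$ be an ample line bundle on an abelian $n$-fold, and let $X$ be the double cover branched over a smooth divisor $D\in|2M|$. Then $K_X^n=2M^n$ and $\chi(\omega_X)=M^n/n!$. Moreover $\chi_{\mathrm{top}}(X)=-\chi_{\mathrm{top}}(D)$, so $c(X)=(2M)^n$. The divisor $Z$ is reduced, and equality holds both in \eqref{sev} and in Theorem \ref{top}.
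\end{example}

\begin{example}[Products of curves]
A product of $n$ curves of genus at least $2$ has finite Albanese morphism and satisfies $K_X^n=2^nn!\,\chi(\omega_X)$. So any constant $C_n$ in Theorem \ref{main} is at least $2^nn!$.
\end{example}

\begin{example}[The Ein--Lazarsfeld threefolds]\label{exEL}
For $i=1,2,3$ let $\Gamma_i\to E_i$ be a double cover of an elliptic curve, with $g(\Gamma_i)\geq2$. Let $X_0$ be the quotient of $\Gamma_1\times\Gamma_2\times\Gamma_3$ by the diagonal involution. It has terminal singularities and ample canonical class, and it is finite over $E_1\times E_2\times E_3$. A resolution $X$ has $\chi(\omega_X)=0$ by \cite{EL}, while $\vol(K_X)=24\prod_i(g(\Gamma_i)-1)$ is arbitrarily large. So both the smoothness of $X$ and the finiteness of $a$ matter in Theorem \ref{main}.
\end{example}

\begin{example}[High ramification]\label{exram}
For the cover $x=t^e$ we have
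\begin{equation}\label{lie}
\mathcal L_{\partial/\partial x}\Bigl(t^j\frac{dt}{t}\Bigr)=\frac{j-e}{e}\;t^{j-e}\,\frac{dt}{t}.
\end{equation}
So the $k$-th derivative of $t^j\,dt/t$ carries the factor $(j-e)(j-2e)\cdots(j-ke)$. For a suitable $j$ with $0<j<e$, this factor is divisible by $p$ already when $k$ is about $p/e$. The Cartier image of the form obtained after dividing by $p$ has a pole, but its order is small compared with $e$ as long as $k/p$ is small.
\end{example}

\section{Severi type inequalities for covers of projective space}

In this section $\pi\colon X\to\PP^n$ is any finite morphism, and $H$, $R$ and $\delta=\delta(\pi)$ are as in Section \ref{cov}. The next proposition is the core of the paper.

\begin{proposition}\label{key}
\begin{enumerate}
\item If $e\geq2$ is an integer and all multiplicities of $R$ are at most $e-1$, then
\[\delta\leq e^n\,n!\,h^0(R).\]
\item Let $r=2n(n+1)$ and let $0=\eps_0<\eps_1<\dots<\eps_r\leq\frac14$ be real numbers. Then there is an index $j<r$ such that
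\[\delta\,(\eps_{j+1}-\eps_j)^n\leq 2\,n!\;h^0\bigl(R+\lfloor4\eps_jR\rfloor\bigr).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a general hyperplane at infinity, with preimage $H_0$, and affine coordinates $z_1,\dots,z_n$ on its complement $\A^n$. Put $X^\circ=X\setminus H_0$. Let $U\subseteq X^\circ$ be the complement of the preimage of the branch divisor. It is affine and \'etale over $\A^n$. For $\xi=(\xi_0,\dots,\xi_n)$ put
\[\ell=\xi_0+\xi_1z_1+\dots+\xi_nz_n,\qquad T^\circ=\{\ell=0\}\subseteq X^\circ .\]

\emph{Step 1: independent classes.}
Let $u\colon U\to X^\circ$ be the inclusion. It is an affine morphism and $\C_{X^\circ}[n]$ is a simple perverse sheaf, so there is an exact sequence of perverse sheaves
\[0\to\C_{X^\circ}[n]\to Ru_*\C_U[n]\to\mathcal F\to0 .\]
Push it forward by the finite morphism $\pi$ and apply Theorem \ref{basic}. For general $\xi\in\C^{n+1}$, the groups $H^i(X^\circ,T^\circ)$ vanish for $i\neq n$. So $H^n(X^\circ,T^\circ)$ has dimension $\delta$ by \eqref{delta}. Moreover it injects into $H^n(U,U\cap T^\circ)$.

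From now on the $\xi_i$ are indeterminates. The same statements hold for de Rham cohomology over the field $\C(\xi)$. Since $X^\circ$ is affine, $H^n_{\mathrm{dR}}(X^\circ,T^\circ)$ is spanned by classes of regular $n$-forms. Hence there are forms
\[\eta_1,\dots,\eta_\delta\in H^0(X^\circ,\omega_X),\]
not depending on $\xi$, whose classes in $H^n_{\mathrm{dR}}(U,U\cap T^\circ)$ are linearly independent over $\C(\xi)$.

Over $\C(\xi)$, choose a smooth projective compactification $Y$ of $U$ with boundary $E$, such that $E+T$ has simple normal crossings. Here $T$ is the closure of $U\cap T^\circ$.

\emph{Step 2: reduction modulo $p$.}
We spread out $X$, $\pi$, the components of $X\setminus U$ and the $\eta_i$ over a finitely generated subring $S\subset\C$, smooth over $\mathbb Z$. We spread out $(Y,E+T)$ over $S[\xi,1/h]$, where some coefficient of $h\in S[\xi]$ is a unit. After enlarging $S$ and replacing $h$ by a multiple, we may assume the following.
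\begin{itemize}
\item The smoothness, \'etaleness and normal crossing properties above hold over the base. The components of $X\setminus U$ have geometrically integral and distinct fibres.
\item Let $D$ be a component of $X^\circ\setminus U$, with ramification index $e_D$. Then $e_D$ is a unit in $S$. Near the generic point of each fibre of $D$ there are \'etale coordinates $(x,s)$ on $\A^n$ and $(t,s)$ on $X$, with $s=(s_1,\dots,s_{n-1})$, such that $D=\{t=0\}$ and $x$ is a unit times $t^{e_D}$.
\item For the finitely many divisors in the statement, $h^0$ is constant on the fibres.
\item The hypercohomology of $\cK_0$ is free and commutes with base change, and the classes $[\eta_i]$ are part of a basis of $\HH^n(\cK_0)$.
\end{itemize}

Let $p$ be a large prime, $\kappa=\overline{\mathbb F}_p$ and $W=W(\kappa)$ the ring of Witt vectors. By smoothness there is a homomorphism $S\to W$. It extends to a homomorphism from $S[\xi,1/h]$ to
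\[\oo=W[\xi]_{(p)}.\]
This is a discrete valuation ring with uniformizer $p$ and residue field $\kappa(\xi)$. We make these base changes. Then $\Lambda=\bigoplus_i\oo\,[\eta_i]$ is a direct summand of $\HH^n(Y_\oo,\cK_0)$.

\emph{Step 3: a chain of lattices.}
The vector fields $v_i=\partial/\partial z_i$ and $v_0=\sum_iz_i\,\partial/\partial z_i$ lift to $U_W$. For $k\geq0$ define operators on $n$-forms by
\[\nabla_{k,0}=\mathcal L_{v_0}+k+1,\qquad \nabla_{k,i}=-\mathcal L_{v_i}\quad(1\leq i\leq n).\]
For $0\leq k<p$ and $m\in\Omega^n(U_W)$ put
\[\sigma_k(m)=\frac{[\ell^km]}{k!}\in\HH^n(Y_\oo,\cK_0)\otimes\Q .\]
For a vector field $v$, the form $\ell^{k+1}\iota_vm$ vanishes on $T$. So its differential has class zero, that is,
\[[\ell^{k+1}\mathcal L_vm]+(k+1)[\ell^k\,v(\ell)\,m]=0.\]
We have $v_i(\ell)=\xi_i$ for $i\geq1$ and $v_0(\ell)=\ell-\xi_0$. Hence, for $k+1<p$,
\begin{equation}\label{mult}
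\sigma_{k+1}(\nabla_{k,i}\,m)=\xi_i\,\sigma_k(m)\qquad(0\leq i\leq n).
\end{equation}

Define $W$-submodules of $\Omega^n(U_W)$ by
\[M_0=\sum_iW\eta_i,\qquad M_{k+1}=\sum_{i=0}^n\nabla_{k,i}M_k,\qquad N_k=(M_k\otimes\Q)\cap\Omega^n(U_W).\]
The forms in $N_k$ have poles of bounded order on $X_W$, so $N_k$ is a free $W$-module of finite rank. By construction $\nabla_{k,i}N_k\subseteq N_{k+1}$, and $\overline N_k=N_k/pN_k$ is a subspace of $\Omega^n(U_\kappa)$. By \eqref{mult}, $\sigma_k(M_k)$ consists of all sums $\sum_iP_i(\xi)[\eta_i]$ with $P_i\in W[\xi]$ homogeneous of degree $k$. Therefore
\begin{equation}\label{rank}
\dim_\kappa\overline N_k\geq\delta\binom{k+n}{n}\qquad(k<p).
\end{equation}

Let $\Lambda_k$ be the $\oo$-span of $\sigma_k(N_k)$. It is contained in $\Lambda\otimes\Q$. The $\xi_i$ are units of $\oo$, so \eqref{mult} gives $\Lambda_k\subseteq\Lambda_{k+1}$.

The pole orders of $\ell$, of the $v_i$ and of the $\eta_i$ along $E$ are bounded independently of $p$. So there is a constant $b_0$, independent of $p$, such that for $m\in N_k$ the form $\ell^km$ has poles of order at most $b_0(k+1)$ along $E$. It is regular on $U_\oo$, so it is a section of $\omega_{Y/\oo}(b_0(k+1)E)$. For $p>b_0$ and $k<p$ we can apply Lemma \ref{denom}. Since $k!$ is a unit and $\Lambda$ is a direct summand, we obtain
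\begin{equation}\label{chain}
\Lambda\subseteq\Lambda_0\subseteq\Lambda_1\subseteq\dots\subseteq\Lambda_{p-1}\subseteq p^{-n(n+1)}\Lambda .
\end{equation}

\emph{Step 4: Cartier images.}
Let $\Delta$ be $0$ or one of the divisors $\lfloor4\eps_jR\rfloor$. Let $V_\Delta$ be the space of forms $m\in\Omega^n(U_\kappa)$ such that
\[\car(z^\alpha m)\in H^0\bigl(X_\kappa,\omega((n+1)H_0+\Delta)\bigr)\qquad\text{for all }\alpha\in[0,p-1]^n .\]
By Section \ref{cartier} we have
\begin{equation}\label{dimV}
\dim_\kappa V_\Delta\leq p^n\,h^0(R+\Delta).
\end{equation}
Since $\car$ kills exact forms, $\car(z^\alpha\mathcal L_{v_i}m)=-\car(v_i(z^\alpha)\,m)$. Hence $V_\Delta$ is stable under all the operators $\nabla_{k,i}$. We claim that
\begin{equation}\label{incl}
\begin{aligned}
\overline N_k&\subseteq V_0&&\text{if }k\leq p/e,\text{ under the hypothesis of (1)},\\
\overline N_k&\subseteq V_{\lfloor4\eps_jR\rfloor}&&\text{if }k\leq\eps_jp .
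\end{aligned}
\end{equation}
To prove this, let $m\in N_k$. We bound the poles of $\car(z^\alpha\overline m)$ along each component of $X_\kappa\setminus U_\kappa$.

The fields $v_i$ are regular on $\PP^n$ and tangent to the hyperplane at infinity, and $\pi$ is \'etale at the generic points of $H_0$. So the pole order of $m$ along $H_0$ is at most that of the $\eta_i$, which is less than $p$. Thus $z^\alpha m$ has a pole of order at most $(n+1)p$ there, and its Cartier image has a pole of order at most $n+1$.

Now let $D$ be a component of $X^\circ\setminus U$. Complete $X_W$ at a general closed point of $D_\kappa$. After translating $s$ and multiplying $t$ by a unit, $\pi$ is given by the inclusion $W[[x,s]]\subseteq W[[t,s]]$ with $x=t^{e_D}$. Let $\mathcal P_k$ be the set of forms
\[\sum_\nu g_\nu(s)\,t^\nu\,\frac{dt}{t}\wedge ds,\qquad g_\nu\in W[[s]],\]
such that $g_\nu=0$ whenever $\nu\leq-e_Dk$, and also whenever $\nu$ is a nonpositive multiple of $e_D$. This is a $W[[x,s]]$-module, and $\mathcal P_0$ consists of the regular forms. On $n$-forms we have $\mathcal L_{gv}m=\mathcal L_v(gm)$. So \eqref{lie} shows that the Lie derivative along any regular vector field of $\A^n_W$ maps $\mathcal P_k$ into $\mathcal P_{k+1}$. Hence $M_k\subseteq\mathcal P_k$. As $\mathcal P_k$ is defined by the vanishing of coefficients, we also have $N_k\subseteq\mathcal P_k$, and so $z^\alpha m\in\mathcal P_k$.

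Modulo $p$, the Cartier image of the form displayed above is
\[\sum_{p\mid\nu}t^{\nu/p}\,\frac{dt}{t}\wedge\car(\overline g_\nu\,ds).\]
Since $g_0=0$, a pole can only come from a term with $\nu=-ip$, where $1\leq i<e_Dk/p$. If $e_Dk\leq p$ there is no such term. This gives the first inclusion in \eqref{incl}. If $k\leq\eps_jp$, such a term forces $e_D\geq2$, and its pole has order
\[i+1\leq2i\leq2\eps_je_D\leq4\eps_j(e_D-1).\]
The multiplicity of $D$ in $R$ is $e_D-1$, so the second inclusion follows.

\emph{Step 5: conclusion.}
For (1) take $k=\lfloor p/e\rfloor$. By \eqref{rank}, \eqref{dimV} and \eqref{incl},
\[\delta\,\frac{(p/e)^n}{n!}\leq\delta\binom{k+n}{n}\leq p^n\,h^0(R).\]

For (2) put $k_j=\lfloor\eps_jp\rfloor$. By \eqref{chain}, the lengths of the $r$ modules $\Lambda_{k_{j+1}}/\Lambda_{k_j}$ add up to at most $n(n+1)\delta$. So one of them has length at most $\delta/2$. Fix such a $j$ and write $k=k_j$, $k'=k_{j+1}$.

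The image of $\Lambda_k$ in $\Lambda_{k'}/p\Lambda_{k'}$ has dimension $\rho\geq\delta/2$ over $\kappa(\xi)$. Choose $m_1,\dots,m_\rho\in N_k$ such that the $\sigma_k(m_i)$ give a basis of this image. For each monomial $\xi^\beta$ of degree $k'-k$, apply to $m_i$ a corresponding sequence of operators $\nabla$. By \eqref{mult} this gives a form $m_{i,\beta}\in N_{k'}$ with
\[\sigma_{k'}(m_{i,\beta})=\xi^\beta\,\sigma_k(m_i).\]
These classes are linearly independent over $\kappa$ in $\Lambda_{k'}/p\Lambda_{k'}$. Hence the forms $\overline m_{i,\beta}$ are linearly independent in $\overline N_{k'}\subseteq\Omega^n(U_\kappa)$.

By \eqref{incl} the $\overline m_i$ lie in $V_{\lfloor4\eps_jR\rfloor}$. This space is stable under the operators $\nabla$, so it contains all the $\overline m_{i,\beta}$. With \eqref{dimV} we get
\[\frac\delta2\cdot\frac{(\eps_{j+1}-\eps_j)^np^n}{n!}\leq\rho\binom{k'-k+n}{n}\leq p^n\,h^0\bigl(R+\lfloor4\eps_jR\rfloor\bigr).\qedhere\]
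\end{proof}

In part (2) the poles depend on $\eps_j$, while the number of forms depends on $\eps_{j+1}$, which we are free to take much larger. The cost of the poles is linear in $\eps_j$.

\begin{lemma}\label{incr}
For $0\leq\theta\leq1$ one has
\[h^0(R+\lfloor\theta R\rfloor)\leq h^0(R)+n\,\theta\,(2R+H)^{n-1}R .\]
\end{lemma}

\begin{proof}
For $n=1$ this is clear, so let $n\geq2$. Write $R=\sum_Dr_DD$. Order the pairs $(D,i)$ with $1\leq i\leq\theta r_D$ so that $i/r_D$ is nondecreasing. We build up $\lfloor\theta R\rfloor$ by adding the corresponding prime divisors in this order. Let $\Delta$ be the divisor reached at the step $(D,i)$, and put $G=(R+\Delta)|_D$. At this step $h^0$ increases by at most $h^0(D,G)$.

Put $\lambda=i/r_D\leq1$. Then $\lambda R-\Delta$ is effective and does not contain $D$. Since $R$ is nef,
\[\vol_D(G+H)\leq((1+\lambda)R+H)^{n-1}D\leq(2R+H)^{n-1}D .\]
If $h^0(D,G)\neq0$, then $|G+H|$ defines a generically finite rational map on $D$. Its image is nondegenerate, so its degree is at least $h^0(D,G+H)-(n-1)$. This degree is also at most $\vol_D(G+H)$. Hence
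\[h^0(D,G)\leq(2R+H)^{n-1}D+n-1\leq n\,(2R+H)^{n-1}D .\]
Each $D$ occurs in at most $\theta r_D$ steps, and summing gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}

We apply the estimates of the previous section to the coverings $X_d$ and pass to the limit.

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=2n(n+1)$. Put $\eps_0=0$ and $\eps_r=\frac14$, and define the other numbers by descending recursion:
\[\eps_j=\frac{1}{2^{n+3}\,n\cdot n!}\Bigl(\frac{\eps_{j+1}}{2n}\Bigr)^n\qquad(1\leq j<r).\]
They depend only on $n$, and $\eps_{j+1}-\eps_j\geq\eps_{j+1}/2$ for all $j$.

Apply Proposition \ref{key}(2) and Lemma \ref{incr} to $\pi_d\colon X_d\to\PP^n$. For each $d$ there is an index $j<r$ such that
\[\delta(\pi_d)\Bigl(\frac{\eps_{j+1}}2\Bigr)^n\leq2\,n!\,\Bigl(h^0(R_d)+4n\,\eps_j\,(2R_d+H_d)^{n-1}R_d\Bigr).\]
Some $j$ occurs for infinitely many $d$. Dividing by $d^{2q}$ and using \eqref{limits}, we obtain
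\[c(X)\Bigl(\frac{\eps_{j+1}}2\Bigr)^n\leq2\,n!\,\chi(\omega_X)+2^{n+2}\,n\cdot n!\;\eps_j\,K_X^n .\]
By Lemma \ref{zeros}, the left-hand side is at least $(\eps_{j+1}/2n)^nK_X^n$. By the choice of $\eps_j$, the last term on the right is at most half of this quantity. Since $\eps_{j+1}\geq\eps_1$, we conclude that
\[K_X^n\leq C_n\,\chi(\omega_X),\qquad C_n=4\,n!\Bigl(\frac{2n}{\eps_1}\Bigr)^n.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The canonical bundle is ample and $K_X^n\leq C_n\chi$. Canonically polarized manifolds of given dimension and bounded volume form a bounded family \cite{KM}.

(2) General sections of $H$ give a finite morphism $\pi\colon X\to\PP^n$, with ramification divisor $R\sim K_X+(n+1)H$. Take an abelian $n$-fold $A'$ and a finite morphism $\phi\colon A'\to\PP^n$. After composing $\phi$ with a general automorphism of $\PP^n$, the fibre product $X'=X\times_{\PP^n}A'$ is smooth by Kleiman's transversality theorem. It is finite over $A'$, and $\omega_{X'}=\omega_{X'/A'}$ is the pull-back of $\O_X(R)$.

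Apply Theorems \ref{main} and \ref{gl} to the components of $X'$. For general $P\in\Pic^0(A')$ we get
\[\deg\phi\cdot R^n\leq C_n\,h^0(\omega_{X'}\otimes P)=C_n\,h^0\bigl(X,\O_X(R)\otimes\pi^*\phi_*P\bigr).\]
The twists of the vector bundle $\phi_*P$ have no intermediate cohomology, so it is a sum of line bundles by Horrocks' criterion. It has no sections, so all of them have negative degree. The last term is therefore at most $C_n\deg\phi\cdot h^0(R-H)$.
\end{proof}

\section{Proof of Theorem \ref{top}}

It remains to compare the ramification of the projections $\pi_d$ with that of the Albanese morphism.

\begin{proof}[Proof of Theorem \ref{top}]
Let $J^1(H_d)$ be the bundle of first order jets of $H_d$, which has rank $n+1$. Since $L$ is very ample, the cokernel of the evaluation map
\[H^0(A,L)\otimes\O_{X_d}\longrightarrow J^1(H_d)\]
is $\Omega^1_{X_d/A}\otimes H_d$. So the maximal minors of this map generate the same ideal as those of $a_d^*\Omega^1_A\to\Omega^1_{X_d}$. The divisorial part of this ideal is the pull-back $Z_d$ of $Z$, which has the same multiplicities as $Z$.

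The divisor $R_d$ is defined by the determinant of the jets of $n+1$ general sections of $L$. Hence it has the same multiplicity as $Z_d$ along each component of $Z_d$. Every other component of $R_d$ meets the open set where the evaluation map is surjective. On that open set $R_d$ is reduced, by Kleiman's transversality theorem. Thus all multiplicities of $R_d$ are at most $e-1$.

Proposition \ref{key}(1) now gives $\delta(\pi_d)\leq e^n\,n!\,h^0(R_d)$. Dividing by $d^{2q}$ and using \eqref{limits}, we get $c(X)\leq e^n\,n!\,\chi(\omega_X)$.
\end{proof}

\end{document}
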